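\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbf H}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\E}{\mathcal E}
\newcommand{\Ed}{\mathsf E}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ab}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\PV}{PV}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
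\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Kodaira--Spencer gravity and mirror symmetry]{Kodaira--Spencer gravity and higher genus mirror symmetry on flat Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mirror conjecture of Bershadsky, Cecotti, Ooguri and Vafa in every genus $g\geq2$ for a class of compact Calabi--Yau threefolds with $b_1=0$. They are flat torus bundles over the Hantzsche--Wendt manifold, and include Igusa's threefold. The B-model is the sum of the Feynman integrals of Kodaira--Spencer gravity, so there is no holomorphic ambiguity to fix. We show that this sum is almost holomorphic on the moduli space, and that its holomorphic limit is the Gromov--Witten potential of the mirror. The proof obtains both sides from one theta form on the moduli space of curves. As an application, we compute both sides in genus two for Igusa's threefold and show that they are nonzero in every genus.
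\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

String theory predicts that counting curves on one Calabi--Yau manifold amounts to expanding a quantum field theory on another. In genus zero only the classical solutions of the field theory matter, and the prediction becomes a statement about periods. In higher genus it is a statement about loops. Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} identified the field theory, which they called Kodaira--Spencer gravity. They conjectured that on a Calabi--Yau threefold the sum of its $g$-loop vacuum diagrams turns into the genus $g$ Gromov--Witten potential of the mirror when the anti-holomorphic moduli are sent to infinity.

Costello and Li \cite{CL} recast the theory, in any dimension, as a problem in Batalin--Vilkovisky quantization. On elliptic curves, Li \cite{Li-VA,Li-elliptic} solved the quantum master equation by means of vertex algebras and proved the mirror conjecture in all genera, extending work of Dijkgraaf \cite{Dijkgraaf}. On compact threefolds, for which the conjecture was made, the B-model became available only recently. Wang and Yan \cite{WY} proved that its Feynman integrals converge. Li and Wang \cite{LW} have announced a solution of the quantum master equation on every compact Calabi--Yau manifold, whose vacuum amplitudes in dimension three are these sums of trivalent diagrams. They leave the comparison with Gromov--Witten theory as a conjecture.

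Several neighboring results are known. In genus one the B-model is an analytic torsion, and the conjecture holds for Calabi--Yau hypersurfaces in projective space \cite{Zinger,FLY,EFM}. In higher genus, the holomorphic anomaly equations predicted by the B-model have been studied directly on the A-side, notably for the quintic \cite{CGL,GJR} and the Schoen threefold \cite{OP}. Such equations leave a holomorphic function undetermined in each genus. For toric Calabi--Yau threefolds, which are not compact, there is an all genus theorem with topological recursion as the B-model \cite{FLZ}. To our knowledge, the Feynman integrals of Kodaira--Spencer gravity have not been matched with nonzero curve counts on a compact threefold in any genus $g\geq2$.

In this paper we match them in all genera $g\ge2$. Our mirror pairs $(X,Y)$ are dual torus fibrations, in the sense of \cite{SYZ}, over the flat three-manifold with $b_1=0$. Both members are projective threefolds with trivial canonical bundle and $h^{1,1}=h^{2,1}=3$. The main result (Theorem \ref{main-thm}) is the identity
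$$
\lim_{\bar\tau\to\infty}\ \boxed{\text{$g$-loop Feynman integrals on $X_\tau$}}\ =\ \boxed{\text{genus $g$ Gromov--Witten potential of $Y$}}
$$
in all three moduli $\tau=(\tau_1,\tau_2,\tau_3)$.

We do not compute either side. We construct a top form $\Theta$ on a finite cover of the moduli space of smooth curves, as a sum of Gaussian Thom forms over homotopy classes of maps to $Y$. Stokes' theorem identifies its integral with the virtual count of stable maps, up to boundary terms that are polynomial in $1/\Im\tau$ (Theorem \ref{thm-A}). Poisson summation along the torus fibers rewrites $\Theta$ as a sum over homotopy classes of maps to $X$. When the fibers of $Y$ shrink, its integral concentrates at the maximally degenerate curves, and each of them contributes one Feynman diagram (Theorem \ref{thm-B}).

The form $\Theta$ is a theta form of Kudla--Millson type \cite{KM}, written in the formalism of Mathai and Quillen \cite{MQ}; see \cite{Garcia} for the link between the two. Amplitudes of this kind for toroidal targets appear in Ooguri--Vafa \cite{OV}. It is a standard idea in physics that T-duality is Poisson summation, and that string amplitudes degenerate to Feynman integrals; for the latter see \cite{ABBF,Tourkine}. Li and Wang \cite{LW} also compare degenerating curves with Schwinger parameters, and Lemma \ref{lem-rank} is an approximate form of their rank identity. The work here lies in controlling the boundary of the moduli space, on one side to reach the virtual class and on the other to reach the renormalized graph integrals.

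As an application, in Section \ref{sec-app} we evaluate the two-loop diagrams of Igusa's threefold and show that its potentials are nonzero in every genus. Our method uses flatness in an essential way, and we treat only the potentials without insertions.

\medskip
\noindent\textbf{Conventions}
\begin{itemize}
\item We fix $g\geq2$ and put $r=3g-3$. The upper half plane is $\HH$.
\item The index $\alpha$ runs over $1,2,3$. Triples such as $\tau$ and $y=\Im\tau$ act as diagonal matrices on $\R^3$ and on the spaces built from it.
\item Real bilinear forms are extended complex bilinearly. A symmetric form $k$ on $W^*$ is also viewed as a map $W^*\to W$.
\item $|\Lambda|$ is the covolume of a lattice $\Lambda$. Integrals over stacks are orbifold integrals.
\item $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. The positive constants $c,C$ may change from line to line and are locally uniform in $\tau$.
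\end{itemize}

\section{Flat mirror pairs and Kodaira--Spencer gravity}

In this section we define the two models and state the main theorem. We then write the Feynman integrals in Schwinger parameters.

\subsection{The mirror pairs}
Let $U=\R^3$ with its dot product. Let $G=\{1,g_1,g_2,g_3\}\subset SO(3)$, where $g_\alpha$ fixes the $\alpha$-th axis and acts by $-1$ on the other two. The formulas
$$
g_1x=(x_1+\tfrac12,\,-x_2,\,-x_3+\tfrac12),\qquad g_2x=(-x_1+\tfrac12,\,x_2+\tfrac12,\,-x_3)
$$
define a free affine action of $G$ on $\T=U/\Z^3$. The quotient is the Hantzsche--Wendt manifold.

Let $\Lambda\subset\Q^3$ be any $G$-invariant lattice, and $\Lambda^*$ its dual. Put
$$
\wt X=\T\times U/\Lambda,\qquad \wt Y=\T\times U/\Lambda^*,\qquad X=\wt X/G,\qquad Y=\wt Y/G,
$$
where $G$ acts linearly on the second factors. We write $(x,w)$ and $(x,\check w)$ for the coordinates.

For $\tau\in\HH^3$, let $X_\tau$ be $X$ with holomorphic coordinates $z_\alpha=w_\alpha+\tau_\alpha x_\alpha$. For $\ep>0$, the coordinates $\zeta_\alpha=x_\alpha+i\ep\check w_\alpha$ define a complex structure on $Y$. Both are free quotients of abelian threefolds. Counting invariant forms shows that they have trivial canonical bundle, $h^{1,0}=h^{2,0}=0$ and $h^{1,1}=h^{2,1}=3$. The forms $\omega_\alpha=dx_\alpha\wedge d\check w_\alpha$ give a basis of $H^2(Y,\R)$. These are Calabi--Yau threefolds of type A in the sense of \cite{OS}, and $\Lambda=\Z^3$ gives Igusa's threefold.

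Let $\nu(\Lambda)=8\,\#(U/\Lambda)^G$. This is the number of fixed points of the \emph{linear} action of $G$ on $\wt X$.

\begin{lem}\label{lem-top}
Let $S$ be a connected graph or curve with an action of $G$.
\begin{enumerate}
\item Let $f:S\to\T$ be equivariant, and let $c$ be a path from a point to its image under $g_\alpha$. Then the period of $f^*dx_\alpha$ on the loop $c\cup g_\alpha c$ is an odd integer.
\item If a class $f^*[dx,dw]\in H^1(S,U\oplus U)$ is realized by an equivariant map $f:S\to\wt X$, then it is realized by exactly $\nu(\Lambda)$ equivariant homotopy classes.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The integral over $c$ lies in $\frac12+\Z$, and $g_\alpha$ preserves $dx_\alpha$.

(2) The difference of two such maps lifts to $\phi:S\to U\oplus U$, with $h\phi-\phi$ constant for each $h\in G$. So $\phi$ minus its $G$-average is constant, and its image in the torus is fixed by the linear action. This fixed point is a complete homotopy invariant, and every fixed point occurs.
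\end{proof}

\subsection{The two models}

\begin{defn}
For $d\in\Q^3$, let $N_{g,d}$ be the degree of the virtual class of the space of connected genus $g$ stable maps $f:C\to Y$ with $\int_Cf^*\omega_\alpha=d_\alpha$. It is independent of $\ep$. The \emph{A-model potential} is
$$
F^A_g(\tau)=\sum_dN_{g,d}\,e^{2\pi i\,d\cdot\tau}.
$$
\end{defn}

Give $X_\tau$ the flat metric $\sum|dz_\alpha|^2/y_\alpha$ and the volume form $\Omega_X=\lambda\,dz_1\wedge dz_2\wedge dz_3$. The fields of Kodaira--Spencer gravity form the algebra $\PV(X_\tau)=\Omega^{0,\bullet}(X_\tau,\wedge^\bullet T_X)$. It carries the divergence operator $\pa$ and the trace $\Tr\mu=\int(\mu\vdash\Omega_X)\wedge\Omega_X$. The interaction is $\frac16\Tr\mu^3$. The regularized propagator $P_{L_0}^L$ is the kernel, with respect to $\Tr$, of
$$
\int_{L_0}^L\pa\bar\pa^*e^{-t[\bar\pa,\bar\pa^*]}\,dt .
$$
For a trivalent graph $\Gamma$, let $W_\Gamma(P_{L_0}^L)$ be the Feynman weight with this vertex and propagator.

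\begin{defn}[\cite{BCOV,CL,WY}]
The \emph{B-model potential} is
$$
F_g^B(\tau)=\lim_{L_0\to0,\ L\to\infty}\ \sum_\Gamma\frac{W_\Gamma(P_{L_0}^L)}{|\Aut\Gamma|},
$$
where $\Gamma$ runs over connected trivalent graphs with first Betti number $g$ and no external legs. Self-loops are allowed.
\end{defn}

These graphs have $2g-2$ vertices and $r$ edges, so $F^B_g$ is proportional to $\lambda^{2-2g}$. As usual in mirror symmetry, we normalize $\Omega_X$ by fixing its period on the torus fiber:
$$
\int_{U/\Lambda}\Omega_X=\lambda|\Lambda|=\lambda_0 .
$$
Here $\lambda_0$ is an absolute constant, independent of $g$, $\tau$ and $\Lambda$. It absorbs the conventions for signs and factors of $\pi$, and is fixed in Proposition \ref{prop-feynman}.

\begin{thm}\label{main-thm}
For every $\Lambda$ and every $g\geq2$, the limit defining $F_g^B$ exists, and
$$
F^B_g(\tau)=\sum_{j_1+j_2+j_3\le 2r}\frac{f_j(\tau)}{y_1^{j_1}y_2^{j_2}y_3^{j_3}}
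$$
for holomorphic functions $f_j$ on $\HH^3$, $j\in\Z_{\ge0}^3$. The series $F_g^A$ converges on $\HH^3$, and
$$
\lim_{\bar\tau\to\infty}F_g^B:=f_0=F_g^A .
$$
\end{thm}

The limit $\bar\tau\to\infty$ has the same meaning as in \cite{Li-VA}. The proof is completed in Section \ref{sec-proof}.

\subsection{Feynman integrals in Schwinger parameters}
Let $\Gamma$ be a graph as above, with edge set $\Ed$, and let $\wt\Gamma\to\Gamma$ be a connected $G$-cover. Let $C^0,C^1$ be the spaces of equivariant $U$-valued cochains on $\wt\Gamma$. Since $U^G=0$, the coboundary $C^0\to C^1$ is injective. Its cokernel $W$ has dimension $r$. The dual $W^*$ consists of \emph{flows} $p=(p_e)$, that is, equivariant $U$-valued cycles. Define forms on $W^*$ and a polynomial on $W^*_\C$ by
$$
N_e(p,p)=p_e\cdot p_e,\qquad N(t)=\sum_{e\in\Ed}t_eN_e,\qquad D_{\wt\Gamma}(p)=\det\,(N_ep)_{e\in\Ed}.
$$
Let $\mathfrak B\subset W_\C$ be the set of classes $f^*[dz]$ of equivariant maps $f:\wt\Gamma\to\wt X$. Put
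\begin{equation}\label{eq-w}
w_{\wt\Gamma}(t)=\sum_{b\in\mathfrak B}e^{-\pi\,p\cdot b}\,\frac{D_{\wt\Gamma}(p)^2}{\det N(t)},\qquad p=(yN(t))^{-1}\bar b .
\end{equation}
This does not depend on the volume form on $W$ used for the two determinants. Finally, put
$$
c_g=(-\tfrac14)^r\,|\Lambda|^{2g-2}\,\nu(\Lambda).
$$

\begin{prop}\label{prop-feynman}
For a suitable absolute constant $\lambda_0\ne0$, and after rescaling the heat time by an absolute constant,
$$
\sum_\Gamma\frac{W_\Gamma(P_{L_0}^L)}{|\Aut\Gamma|}=c_g\sum_{\wt\Gamma}\frac1{|\Aut\wt\Gamma|}\int_{[L_0,L]^{\Ed}}w_{\wt\Gamma}(t)\,dt .
$$
The sum is over connected $G$-covers of trivalent genus $g$ graphs, and $\Aut\wt\Gamma$ is the group of equivariant automorphisms.
\end{prop}

\begin{proof}
Write $\theta_\alpha=\pa/\pa z_\alpha$ and $\eta_\alpha=d\bar z_\alpha$ for the odd generators. Up to absolute constants, $\Tr$ is $\lambda^2\int d^6z\,d^3\theta\,d^3\eta$, and $\pa$ and $\bar\pa^*$ are $\sum\pa_{z_\alpha}\pa_{\theta_\alpha}$ and $\sum y_\alpha\pa_{z_\alpha}\pa_{\eta_\alpha}$. On $\C^3$, the integrand of the propagator is therefore an absolute constant times
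$$
\lambda^{-2}\prod_\alpha\frac{e^{-\pi|z_\alpha|^2/y_\alpha t}}{y_\alpha t}\ \cdot\ (p\cdot\pa_\theta)(\theta_1\theta_2\theta_3)\ \cdot\ (yp\cdot\pa_\eta)(\eta_1\eta_2\eta_3),\qquad p=\frac{\bar z}{yt}.
$$
Here $z,\theta,\eta$ denote differences between the two ends. On $X$ we sum this kernel over $\pi_1(X)$. Then $W_\Gamma$ becomes a sum over homotopy classes of maps $\Gamma\to X$.

If the induced $G$-cover is disconnected, its monodromy fixes a nonzero vector of $U$. The integrand is invariant under translating all $\theta$'s along this vector, so its Berezin integral vanishes. If the cover is connected, the image of $\pi_1(\Gamma)$ has trivial centralizer. Indeed, the square of a centralizing element is a $G$-invariant translation, and $\pi_1(X)$ is torsion free. So the integral over the vertices unfolds to $C^0_\C$. By Lemma \ref{lem-top}(2), the sum over graphs and homotopy classes becomes $\nu(\Lambda)\sum_{\wt\Gamma}|\Aut\wt\Gamma|^{-1}\sum_{b\in\mathfrak B}$.

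Give $W$ the quotient volume form. Up to sign, the $\theta$-integral is the determinant $J(p)$ of the classes in $W_\C$ of the $r$ cochains $p_e$. With the same sign, the $\eta$-integral is $J(yp)=(y_1y_2y_3)^{g-1}J(p)$. Separating the two integrals gives a further sign $(-1)^{g-1}$, from the odd measures at the $2g-2$ vertices.

The polynomial $J(p)^2$ is anti-holomorphic in the positions of the vertices. Its Gaussian average is therefore its value at the center of the Gaussian. At the center $p$ is a flow with $yN(t)p=\bar b$, and $J(p)=D_{\wt\Gamma}(p)$. The Gaussian itself integrates to $e^{-\pi p\cdot b}/\det(yN(t))$. The powers of $y_1y_2y_3$ cancel, and we obtain the summand of \eqref{eq-w} times $(c'\lambda^{-2})^{g-1}$, for an absolute constant $c'\neq0$. Take $\lambda_0^2=-64c'$.
\end{proof}

\section{Theta forms and Gromov--Witten invariants}

In this section we construct the theta form and compare its integral with the virtual class. The parameter $\ep$ is fixed, and constants may depend on it.

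\subsection{Covers and periods}\label{sec-periods}
Let $\M$ be the stack of connected unramified $G$-covers $\wt C\to C$ of smooth genus $g$ curves. Let $\Mb$ be its compactification by twisted covers \cite{ACV}. It is smooth and proper of dimension $r$, with normal crossing boundary.

The local system $H=H^1(\wt C,U)^G=\bigoplus_\alpha H_\alpha$ on $\M$ has rank $2r$. It carries the symplectic form $\ab{m,n}=\int_Cm\wedge n$, the Hodge star $*$, and the Hodge metric $(m,n)=\ab{m,*n}$. As a real bundle, $H$ is isomorphic to the holomorphic bundle
$$
\E=H_\C/H^{1,0}=H^1(\wt C,\mathcal O\otimes U)^G ,
$$
and the last expression extends $\E$ to $\Mb$.

By a \emph{chart} we mean a small closed polydisc uniformizing a neighborhood of a point of $\Mb$. Let $\Ed$ be the set of nodes of $C$ at the center, and $\gamma_e$ their vanishing cycles. The coordinates are $e^{2\pi iu_e}$ for $e\in\Ed$, together with $r-|\Ed|$ further coordinates $u_j$. We write
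$$
u_e=\varphi_e+iT_e,\qquad 0\le\varphi_e\le1,\quad T_e\geq1 .
$$

Complete the $\gamma_e$ to a pants decomposition of $C$. By Riemann--Hurwitz, every component of a $G$-cover of a pair of pants has genus zero. So the classes with zero periods on all lifted pants curves form a Lagrangian $W\subset H$. Taking periods identifies $W^*=H/W$ with the space of flows on the dual graph of the lifted decomposition. We write $p_e$ for the value of a flow on a lift of $\gamma_e$.

Choose a rational Lagrangian complement to $W$ in each $H_\alpha$. Write $h=(h',h'')\in W^*\oplus W$, so that $\ab{m,n}=m'\cdot n''-m''\cdot n'$. Then $H^{1,0}=\{h''=\Omega h'\}$, where the period matrix $\Omega=\Omega_1+i\Omega_2$ is symmetric and block diagonal in $\alpha$. We use the classical description of its degeneration \cite[Chapter III]{Fay}:
\begin{equation}\label{eq-period}
\Omega=\sum_eu_eN_e+\Omega_0,\qquad \Omega_2\asymp 1+\sum_eT_eN_e .
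\end{equation}
Here $\Omega_0$ is holomorphic on the chart. The form $N_e(p,p)$ is a positive multiple of $p_e\cdot p_e$, and equals it if the cover is trivial over $\gamma_e$. Moreover,
$$
\sigma(h)=h''-\Omega h'\in W_\C
$$
gives a holomorphic trivialization of $\E$ over the whole chart. For real $h$ we have $\sigma(*h)=i\sigma(h)$ and $(h,h)=\Omega_2^{-1}(\sigma h,\overline{\sigma h})$.

Let $L(\Lambda)\subset H$ be the image of $H^1(C,\Lambda)$, with twisted coefficients. By Poincar\'e duality, $L(\Lambda)$ and $L(\Lambda^*)$ are dual lattices. The classes $(m,n)=f^*[dx,d\check w]$ of equivariant maps $f:\wt C\to\wt Y$ form the set $\mathfrak m\times L(\Lambda^*)$, where $\mathfrak m$ is either empty or a rational coset of $L(\Z^3)$. Such a map has degrees $d_\alpha=\ab{m_\alpha,n_\alpha}$. We attach to it the section
\begin{equation}\label{eq-s}
s_{m,n}=n-\ep^{-1}{*m},\qquad \sigma(s_{m,n})=b-\Omega a,\qquad (a,b)=n-i\ep^{-1}m .
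\end{equation}
It is holomorphic, and it vanishes exactly where $f^*[d\zeta]=m+i\ep n$ has type $(1,0)$.

\subsection{Thom forms}
We use the Thom form of \cite{MQ} in its Fourier representation. Choose an oriented real frame of $\E$, with fiber coordinates $s\in\R^{2r}$. Introduce dual odd variables $\chi$ and dual even variables $p$, and put $Q=d+p\cdot\pa_\chi$. Under a change of frame, $\chi$ transforms linearly and $p$ transforms as $Q\chi$.

\begin{defn}
A \emph{gauge} is a globally defined expression $\Psi=k(\chi,p)+A(\chi,\chi)$, where $k$ is a metric on $\E^*$ and, in each frame, $A$ is a skew matrix of one-forms. Its Thom form is
\begin{align}
\Th_\Psi&=\int dp\,d\chi\ e^{Q(2\pi i\chi\cdot s-\pi\Psi)}\notag\\
&=\int dp\ e^{2\pi ip\cdot s-\pi k(p,p)}\int d\chi\ \exp\Big(-2\pi i\,\chi\cdot\big(ds+i(\tfrac12dk+A)p\big)-\pi\,dA(\chi,\chi)\Big).\label{eq-thom}
\end{align}
We normalize by $\int d\chi\,e^{-2\pi i\chi\cdot\xi}=\xi_1\wedge\dots\wedge\xi_{2r}$ for one-forms $\xi_j$.
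\end{defn}

The measure $dp\,d\chi$ is invariant under changes of frame and under $Q$. So $\Th_\Psi$ is a closed form on $\E$. It is $e^{-\pi k^{-1}(s,s)}$ times a polynomial in $s$, and its integral over each fiber is one. Convex combinations of gauges are gauges.

For $\mu\in\R_{>0}^3$, the \emph{Hodge gauge} $\Psi_\mu$ on $\M$ is defined in a flat frame of $H$: we take $A=0$, and $k$ is $\mu$ times the dual Hodge metric. Now pass to the frame given by $(\Re\sigma,\Im\sigma)$, with dual variables $(\chi_1,\chi_2)$. The flat variables are $\chi''=\chi_1$ and $\chi'=-\Omega_1\chi_1-\Omega_2\chi_2$. Substitution gives
\begin{equation}\label{eq-hodge}
\Psi_\mu=\mu\Omega_2(\chi_1,p_1)+\mu\Omega_2(\chi_2,p_2)+\chi_2\cdot\mu\,d\Omega_1\,\chi_1 .
\end{equation}

Thus $k$ grows like $T_e$, and $A$ has the singular part $d\varphi_e$. We want to vary these two singularities separately. The tensor $N_e(\chi_1,\chi_2)$ does not depend on the chart, since it involves only the period over $\gamma_e$ of a holomorphic differential in $\E^*$. A change of chart alters $d\varphi_e$ by a smooth form. A partition of unity therefore gives $\wedge^2\E$-valued one-forms $R_\alpha$ on $\M$ such that, in every chart,
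$$
R_\alpha-\sum_e\chi_2\cdot d\varphi_e\,N_{e,\alpha}\,\chi_1
$$
is smooth across the boundary. Here $N_{e,\alpha}$ is the $\alpha$-block of $N_e$. For $\kappa\in\R^3$ put
$$
\Psi(\mu,\kappa)=\Psi_\mu+\sum_\alpha(\kappa_\alpha-\mu_\alpha)R_\alpha .
$$

\subsection{The theta form}

\begin{defn}
A gauge is \emph{admissible} for $\tau$ if $k\le(\ep y)^{-1}\Omega_2$, and it is either one of the $\Psi(\mu,\kappa)$ or a smooth gauge on $\Mb$. Its \emph{residue} is $\kappa$ in the first case and $0$ in the second. Its \emph{theta form} is
$$
\Theta_\Psi(\tau)=\nu(\Lambda^*)\sum_{m\in\mathfrak m,\ n\in L(\Lambda^*)}e^{2\pi i\ab{\tau m,n}}\ s_{m,n}^*\Th_\Psi .
$$
\end{defn}

The exponential factors in the summand have modulus at most $e^{-\pi\ep(yn,n)-\pi\ep^{-1}(ym,m)}$. So $\Theta_\Psi$ is a smooth top form on $\M$.

\begin{lem}\label{lem-stokes}
For admissible $\Psi$, the form $\Theta_\Psi(\tau)$ is integrable on $\M$, locally uniformly in $\tau$. Its integral depends on $\Psi$ only through the residue.
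\end{lem}

\begin{proof}
Let $\Psi^0,\Psi^1$ be admissible with residue $\kappa$. The gauge $(1-\rho)\Psi^0+\rho\Psi^1$ on $\M\times[0,1]$ has a closed theta form $\wt\Theta$. In a chart, $k$ is a smooth tensor plus a combination of the $T_eN_{e,\alpha}$, and $k\gtrsim1$. If $\kappa\neq0$, then also $k\gtrsim\Omega_2$. The singular part of $A$ is $\sum\chi_2\cdot\kappa\,d\varphi_eN_e\chi_1$. It is closed because $\kappa$ is independent of $\rho$, so $dA$ is smooth.

Fix $a$ in \eqref{eq-s}. Then $b=(n'',-\ep^{-1}m'')\in W\oplus W$ runs over a coset of a fixed lattice, and $\ab{\tau m,n}=(\tau m',\ep\tau n')\cdot b$. Apply Poisson summation in $b$ to \eqref{eq-thom}. Up to coefficients of constant modulus, $\wt\Theta$ is the sum over $a$ and $p$ of
\begin{equation}\label{eq-ham}
e^{-2\pi ip\cdot\Omega a-\pi k(p,p)}\int d\chi\,\exp\Big(-2\pi i\,\chi\cdot\big(-d\Omega\,a+i(\tfrac12dk+A)p\big)-\pi\,dA(\chi,\chi)\Big),
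\end{equation}
where $p+(\tau m',\ep\tau n')$ runs over a fixed real lattice. A direct computation gives
\begin{equation}\label{eq-energy}
(m'_\alpha,\ep n'_\alpha)\cdot\Omega a=\ep\,\Omega_2(a_\alpha,\bar a_\alpha).
\end{equation}
Hence $\Im p\cdot\Omega a=-\ep\,\Omega_2(ya,\bar a)$, while admissibility gives $k(\Im p,\Im p)\le\ep\,\Omega_2(ya,\bar a)$. The first factor of \eqref{eq-ham} thus has modulus at most
\begin{equation}\label{eq-gauss}
\exp\big(-\pi k(\Re p,\Re p)-\pi\ep\,\Omega_2(ya,\bar a)\big).
\end{equation}
In the coordinates $u$, the second factor grows at most polynomially in $a$, $p$ and the $T_e$.

We claim that each occurrence of $d\varphi_e$ comes with a factor $O(e^{-cT_e})$. There are three sources.
\begin{itemize}
\item A form that is smooth across the boundary. Its coefficient of $d\varphi_e$ is $O(e^{-2\pi T_e})$.
\item The term $du_e\,N_ea$. If $N_ea\neq0$, then $N_e(a,\bar a)\ge c$ by discreteness, and \eqref{eq-gauss} gives the decay.
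\item The term $\kappa\,d\varphi_e\,N_ep$. We may assume $N_ea=0$, so that $N_ep$ is real and lies in a fixed discrete group. If the term is nonzero, then $k\gtrsim\Omega_2$ and $N_ep\ne0$, and again \eqref{eq-gauss} gives the decay.
\end{itemize}
A top form contains every $d\varphi_e$, and a fixed positive power of \eqref{eq-gauss} suffices to sum over $a$ and $p$. Hence $\Theta_{\Psi^0}$ and $\Theta_{\Psi^1}$ are $O(e^{-c\sum T_e})$.

Let $T$ be a function on $\M$ that equals $\sum T_e$ plus a smooth function in each chart. The same argument shows that $dT\wedge\wt\Theta$ is integrable. Apply Stokes' theorem to $\psi(T/T_0)\wt\Theta$, where $\psi$ has compact support and equals $1$ near $0$. The term containing $\psi'$ is $O(1/T_0)$. Letting $T_0\to\infty$ gives $\int\Theta_{\Psi^0}=\int\Theta_{\Psi^1}$.
\end{proof}

\subsection{Comparison with the virtual class}
From now on, $\Theta_\ep(\tau)$ denotes the theta form of the Hodge gauge $\Psi_\kappa$ with $\kappa=(\ep y)^{-1}$.

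\begin{thm}\label{thm-A}
There are polynomials $P_{d,\ep}$ in three variables, of degree at most $2r$, such that
$$
\int_\M\Theta_\ep(\tau)=\sum_dP_{d,\ep}(y_1^{-1},y_2^{-1},y_3^{-1})\,e^{2\pi i\,d\cdot\tau},\qquad P_{d,\ep}(0)=N_{g,d}.
$$
\end{thm}

\begin{proof}
\emph{Step 1}: Polynomiality. Fix $\mu$. On the region $\ep y_\alpha\mu_\alpha<1$, the integral $I(\tau,\kappa)=\int\Theta_{\Psi(\mu,\kappa)}(\tau)$ is holomorphic and periodic in $\tau$. By \eqref{eq-thom} it is a polynomial of degree at most $2r$ in $\kappa$. By Lemma \ref{lem-stokes} it is independent of $\mu$, and hence defined on all of $\HH^3$. Since $\Psi(\kappa,\kappa)=\Psi_\kappa$, we get $\int\Theta_\ep=I(\tau,(\ep y)^{-1})$. This gives the expansion, and $P_{d,\ep}(0)$ is the $d$-th Fourier coefficient of $I(\tau,0)$.

Let $\Psi$ be a smooth gauge on $\Mb$. For small $\delta>0$ the gauge $\delta\Psi$ is admissible with residue $0$. So by Lemma \ref{lem-stokes},
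\begin{equation}\label{eq-Pd}
P_{d,\ep}(0)=\nu(\Lambda^*)\int_\M\ \sum_{\deg(m,n)=d}(\delta^{-1/2}s_{m,n})^*\Th_\Psi .
\end{equation}

\emph{Step 2}: Localization. Let $\mathcal N$ be the space of pairs consisting of a point of $\Mb$ and a degree $d$ class $(m,n)$ of an equivariant map $\wt C\to\wt Y$. Here $\wt C$ may be nodal. A class on a smooth fiber extends across the divisor $e$ exactly when $N_ea=0$. Indeed, Lemma \ref{lem-top}(1) then shows that the cover is trivial over $\gamma_e$, so the map can be made equivariantly constant on the lifts of $\gamma_e$. Thus $\mathcal N$ is a complex orbifold, \'etale over $\Mb$. The $s_{m,n}$ form one holomorphic section $s$ of $\E$ on $\mathcal N$, and \eqref{eq-Pd} is an integral over $\mathcal N$.

In a chart, \eqref{eq-energy} gives $\ep\,\Omega_2(a,\bar a)=\sum d_\alpha-(m',\ep n')\cdot\sigma(s)$. Measuring $s$ in a smooth metric, we deduce from \eqref{eq-period} that
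$$
|a|\lesssim1+|s|,\qquad T_e\lesssim(1+|s|)^2\ \text{ if }N_ea\neq0,\qquad |b|\lesssim(1+|s|)^3 .
$$
So $|s|$ is a proper function on $\mathcal N$. The integrand in \eqref{eq-Pd} is smooth across the divisors with $N_ea=0$, and is bounded by $e^{-c|s|^2/\delta}$ times a polynomial in $\delta^{-1/2}$, $|a|$ and $|s|$. The displayed bounds show that the region $|s|\geq1$ contributes $o(1)$ as $\delta\to0$. Hence $P_{d,\ep}(0)$ is $\nu(\Lambda^*)$ times the Euler number of $\E$ localized on the compact zero scheme $Z$ of $s$.

\emph{Step 3}: Stable maps. Since $Y$ contains no rational curves, a genus $g$ stable map to $Y$ has stable source. It induces a $G$-cover of the source. Let $M$ be the open and closed substack of degree $d$ maps for which this cover is connected.

We claim that $M\to Z$ is \'etale of degree $\nu(\Lambda^*)$. Take a family in $\mathcal N$ over a possibly nonreduced base. By the exponential sequence of the complex torus $\wt Y$, its class comes locally from a holomorphic map to $\wt Y$ if and only if $s=0$. These maps then form a torsor under $\wt Y$, on which $G$ acts. The fixed locus is smooth over the base, of relative dimension zero because $U^G=0$. It is nonempty, since averaging as in Lemma \ref{lem-top}(2) shows that some translate of a holomorphic representative is equivariant. So its fibers have $\nu(\Lambda^*)$ points, as claimed.

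The obstruction theory of $M$ relative to the moduli of curves \cite{Behrend} has $H^0(f^*T_Y)=0$ and $H^1(f^*T_Y)=\E$. The virtual class is therefore the intersection of the zero section of $\E$ with an embedded copy of the pulled back normal cone of $Z$ in $\mathcal N$. Whatever the embedding, this is the pullback of $\{c(\E)\cap\operatorname{Segre}(Z,\mathcal N)\}_0$, which is the localized Euler class \cite[Proposition 6.1 and \S14.1]{Fulton}. Thus $M$ contributes $P_{d,\ep}(0)$ to $N_{g,d}$.

Finally, a map with monodromy $K\neq G$ lifts to $\wt Y/K$. An elliptic curve acts on $\wt Y/K$ by translations along an axis fixed by $K$. It acts on the stable maps with finite stabilizers, because their sources are stable. As for abelian varieties \cite{BOPY}, the virtual class is pulled back from the quotient by this action. Having dimension zero, it vanishes.
\end{proof}

\section{T-duality and higher genus mirror symmetry}

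In this section we rewrite $\Theta_\ep$ in terms of maps to $X_\tau$ and let $\ep\to0$.

\subsection{Poisson summation along the fibers}
The classes $z=f^*[dz]$ of equivariant maps $\wt C\to\wt X$ form the set $\mathfrak z=L(\Lambda)+\tau\mathfrak m\subset H_\C$. In a chart, define a polynomial on $W_\C^*$ by
$$
D(p)=\det\Big(\frac{\pa\Omega}{\pa u_1}p,\dots,\frac{\pa\Omega}{\pa u_r}p\Big).
$$
Let $\overline D$ be the polynomial with conjugate coefficients, and let $|du|^2$ be Lebesgue measure.

\begin{prop}\label{prop-T}
With $\kappa=(\ep y)^{-1}$ and $p=\kappa\Omega_2^{-1}(\bar z''-\Omega_1\bar z')$,
\begin{equation}\label{eq-B}
\Theta_\ep(\tau)=c_g\sum_{z\in\mathfrak z}e^{-\pi(\kappa z,\bar z)}\,D(p+i\kappa\bar z')\,\overline D(p-i\kappa\bar z')\,\frac{|du|^2}{\det\Omega_2}.
\end{equation}
\end{prop}

\begin{proof}
Use \eqref{eq-thom} in a flat symplectic frame, where $A=0$, and apply Poisson summation in $n$. The integral over covectors becomes $|L(\Lambda^*)|^{-1}$ times a sum over the covectors $-\ab{z,\cdot\,}$, with $z\in L(\Lambda)+\tau m$. The metric $k$ sends this covector to $-\kappa{*z}$. Since $\kappa(z-\bar z)=2i\ep^{-1}m$, the exponent and the vector of one-forms in \eqref{eq-thom} become
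$$
2\pi i\ep^{-1}(z,m)-\pi(\kappa z,z)=-\pi(\kappa z,\bar z),\qquad -d\big({*}(\ep^{-1}m+\tfrac i2\kappa z)\big)=-\tfrac i2\,d(\kappa{*\bar z}).
$$
Writing $\vol=\bigwedge_jdh'_j\wedge dh''_j$ on $H_\C$, we obtain
$$
\Theta_\ep=(-\tfrac14)^r\frac{\nu(\Lambda^*)}{|L(\Lambda^*)|}\sum_{z\in\mathfrak z}e^{-\pi(\kappa z,\bar z)}\,(\kappa{*\bar z})^*\vol .
$$
Now $-\kappa{*\bar z}=(p,\ \Omega_1p-\kappa\Omega_2\bar z')$. Put $\xi=d\Omega_1p-\kappa\,d\Omega_2\bar z'$ and $\xi'=d\Omega_2p+\kappa\,d\Omega_1\bar z'$. Then $dp=-\Omega_2^{-1}\xi'$, so $(\kappa{*\bar z})^*\vol=(\det\Omega_2)^{-1}\bigwedge_j\xi_j\wedge\xi'_j$. The identities
$$
\xi+i\xi'=d\Omega\,(p+i\kappa\bar z'),\qquad \xi-i\xi'=d\overline\Omega\,(p-i\kappa\bar z')
$$
give \eqref{eq-B} up to the constant.

It remains to show that $|L(\Lambda)|=|\Lambda|^{2g-2}\nu(\Lambda)/\nu(\Lambda^*)$, and to apply this to $\Lambda^*$. The torsion of $H^1(C,\Lambda)$ has order $\nu(\Lambda)/8$, and $H^2(C,\Lambda)$ has order $\nu(\Lambda^*)/8$. If $\Lambda_1\subset\Lambda_2$ has index $j$, then $H^\bullet(C,\Lambda_2/\Lambda_1)$ has multiplicative Euler characteristic $j^{2-2g}$. By the long exact sequence, the ratio of the two sides is the same for $\Lambda_1$ and $\Lambda_2$. It equals one for the self-dual lattice $\Z^3$.
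\end{proof}

\subsection{The field theory limit}
Each cover $\wt\Gamma$ in Proposition \ref{prop-feynman} is the dual graph of a point of $\Mb$ with automorphism group $\Aut\wt\Gamma$. We call a chart centered at such a point a \emph{graph chart}. There the two meanings of $W$ and $N_e$ agree. Also $\mathfrak z\cap W_\C=\mathfrak B$, since a map with zero periods on the vanishing cycles factors through $\wt\Gamma$ up to equivariant homotopy.

Put $t_e=\ep T_e$ and let $\ep\to0$ with $t$ fixed. By \eqref{eq-period}, $\ep\Omega_2$ tends to $N(t)$, and both $D$ and $\overline D$ tend to $D_{\wt\Gamma}$. So the terms of \eqref{eq-B} with $z'=0$ have the pointwise limit
\begin{equation}\label{eq-pointwise}
c_g\,w_{\wt\Gamma}(t)\prod_edt_e\,d\varphi_e .
\end{equation}
The next theorem says that these limits account for the whole integral. It is proved in Appendix \ref{app}.

\begin{thm}\label{thm-B}
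Each $w_{\wt\Gamma}$ is bounded by an integrable function on $\R_{>0}^{\Ed}$, and $\int_\M\Theta_\ep$ is bounded for $0<\ep\le1$. Both bounds are locally uniform in $\tau$. Moreover,
$$
\lim_{\ep\to0}\int_\M\Theta_\ep(\tau)=c_g\sum_{\wt\Gamma}\frac1{|\Aut\wt\Gamma|}\int_{\R_{>0}^{\Ed}}w_{\wt\Gamma}(t)\,dt .
$$
\end{thm}

\subsection{Proof of Theorem \ref{main-thm}}\label{sec-proof}
By Proposition \ref{prop-feynman} and Theorem \ref{thm-B}, $F_g^B$ exists, is continuous, and is the locally bounded limit of $\int_\M\Theta_\ep$. So the Fourier coefficients in $\Re\tau$ converge. By Theorem \ref{thm-A}, this means that $P_{d,\ep}(y^{-1})$ converges for every $y\in\R_{>0}^3$. The degrees of these polynomials are bounded, so their coefficients converge. Let $P_d=\sum_jP_{d,j}\,y^{-j}$ be the limit. Then $P_{d,0}=N_{g,d}$, and the $d$-th Fourier coefficient of $F_g^B$ is $e^{-2\pi d\cdot y}P_d$.

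Interpolating at finitely many points near any given $y^0$ shows that $|P_{d,j}|\le Ce^{2\pi d\cdot y^0+\delta|d|}$ for every $\delta>0$, with $C$ independent of $d$. Since $y^0$ is arbitrary, the series $f_j=\sum_dP_{d,j}e^{2\pi id\cdot\tau}$ converge absolutely and locally uniformly on $\HH^3$. Hence $F_g^B=\sum_jf_j\,y^{-j}$ and $f_0=F_g^A$. \qed

\section{Application: curves on Igusa's threefold}\label{sec-app}

In this section $\Lambda=\Z^3$, so that $\wt Y=E_1\times E_2\times E_3$ is a product of elliptic curves.

\subsection{Two loops}
Put
$$
\phi(\tau)=\sum_{m\ge1\text{ odd}}\ \sum_{n\geq1}n\,q^{mn/2}=q^{1/2}+2q+4q^{3/2}+\cdots,\qquad q=e^{2\pi i\tau}.
$$

\begin{prop}\label{prop-two}
We have
$$
F_2^B=128\prod_\alpha\Big(\phi(\tau_\alpha)+\frac1{8\pi y_\alpha}\Big),\qquad F_2^A=128\,\phi(\tau_1)\phi(\tau_2)\phi(\tau_3).
$$
\end{prop}

\begin{proof}
Here $c_2=-1$. Each $\alpha$-component of $W^*$ is a line, and we take a primitive integral flow as its basis. Then $\mathfrak B=\prod_\alpha(\Z+\tau_\alpha(\Z+\frac12))$ and $N(t)=\operatorname{diag}(l_1,l_2,l_3)$. There are two graphs, each with six connected $G$-covers.

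The theta graph has $12$ automorphisms. Up to numbering, $l=(t_2+t_3,t_1+t_3,t_1+t_2)$ and $D_{\wt\Gamma}=\pm2p_1p_2p_3$. The vector $l$ fills the cone defined by the triangle inequalities.

The dumbbell has $8$ automorphisms. Up to permutation, $l=(t_1,t_2,t_1+t_2+4t_3)$ and $D_{\wt\Gamma}=\pm4p_1p_2p_3$. Each of the three remaining cones of $\R_{>0}^3$ occurs for two covers.

The Jacobians of $t\mapsto l$ are $2$ and $4$. So $(p_1p_2p_3)^2\,dl$ has the same weight on all four cones:
$$
\frac6{12\cdot4}\cdot\frac{2^2}2=\frac2{8\cdot4}\cdot\frac{4^2}4=\frac14 .
$$
The integral therefore factors:
$$
F_2^B=-\frac14\prod_\alpha\int_0^\infty\sum_{b\in\Z+\tau_\alpha(\Z+\frac12)}e^{-\pi|b|^2/y_\alpha l}\,\frac{\bar b^2\,dl}{y_\alpha^2l^3}.
$$
Insert $l^{-s}$ and let $s\to0^+$. Each factor becomes $\pi^{-2}\lim\sum b^{-2}|b|^{-2s}$, which by Hecke summation is $-8\phi(\tau_\alpha)-1/(\pi y_\alpha)$. The formula for $F_2^A$ follows from Theorem \ref{main-thm}.
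\end{proof}

\subsection{Nonvanishing in every genus}

\begin{prop}
For $d=(\frac12,\frac12,\frac12)$ and all $g\geq2$, we have $N_{g,d}=256\,(-1)^g/(2g-2)!$. In particular, both sides of Theorem \ref{main-thm} are nonzero.
\end{prop}

\begin{proof}
Deform the $E_\alpha$ to very general elliptic curves. Let $C$ be the normalization of a noncontracted component of a degree $d$ stable map. Let $K$ be its monodromy group, and $\wt C$ a component of its cover. The map $\wt C\to E_\alpha$ has degree at most $|K|/2$, so $K\neq1$. It cannot be an isomorphism if a nontrivial element of $K$ has fixed points on $E_\alpha$.

If $K=\ab{g_1}$, it follows that $\wt C$ is $E_1$ times a fixed point of $g_1$. Such curves in different directions are disjoint in $Y$, because for instance $g_1$ and $g_2$ have no common fixed point on $E_3$. They cannot form a connected curve of degree $d$. So some component has $K=G$.

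For this component each map $\wt C\to E_\alpha$ is nonconstant, since $g_\alpha$ translates $E_\alpha$. So it has degree two, and all other components are contracted. Also $g(C)\ge2$, since $G$ acts freely on $\wt C$ and nontrivially on its differentials. The covering involution $\iota_\alpha$ of $\wt C\to E_\alpha$ commutes with $G$, and its invariant differentials are the multiples of $d\zeta_\alpha$. Hence it induces the hyperelliptic involution of $C$, and $\iota_1\iota_2\in G$.

The element $\iota_1\iota_2$ acts by $-1$ on $d\zeta_1$. So it acts freely, which shows that $C$ is embedded in $Y$. On the isotypic component of $d\zeta_1$, which has dimension $g(C)-1$, both $\iota_1\iota_2$ and $\iota_2$ act by $-1$. So $\iota_1$ acts trivially there, and $g(C)=2$.

In genus two, the equation $s=0$ prescribes the three diagonal entries of $\Omega$. For very general $E_\alpha$ its zeros are nondegenerate, by Sard's theorem. So the curves $C$ are infinitesimally rigid, and there are $128$ of them by Proposition \ref{prop-two}. By \cite{Pand}, an infinitesimally rigid smooth curve of genus $h$ contributes $(2\sin\frac u2)^{2h-2}$ to $\sum_gN_{g,d}u^{2g-2}$ in its own class. The total is $128(2-2\cos u)$.
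\end{proof}

\appendix

\section{Estimates for the field theory limit}\label{app}

We prove Theorem \ref{thm-B}. All constants are now independent of $\ep\in(0,1]$. By a partition of unity we may work in one chart. Put
$$
t_e=\ep T_e\geq\ep,\qquad k=\ep y\,\Omega_2=y\Big(\sum_et_eN_e+\ep\Im\Omega_0\Big)\asymp\ep+\sum_et_eN_e .
$$
In \eqref{eq-B}, put $b=z''-\Omega_1z'$. Then
$$
p=k^{-1}\bar b,\qquad(\kappa z,\bar z)=\kappa\Omega_2(z',\bar z')+k^{-1}(b,\bar b).
$$
Up to a measure of finite mass in the remaining variables,
\begin{equation}\label{eq-measure}
\frac{|du|^2}{\det\Omega_2}\asymp\frac{\ep^{\,r-|\Ed|}}{\det k}\prod_edt_e .
\end{equation}
All $\pa\Omega/\pa u_j$ are bounded, and
\begin{equation}\label{eq-column}
\pa\Omega/\pa u_e=N_e+O(e^{-2\pi T_e}).
\end{equation}

\subsection*{Two lemmas}
For fixed $z'$, the vector $b$ runs over a coset of a fixed lattice in $W_\C$. The first lemma resums it in some directions only. We write $k_K$ for the restriction of $k$ to a subspace $K$.

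\begin{lem}\label{lem-partial}
Let $K\subset W^*$ be zero or an intersection of kernels of the $N_e$. For every polynomial $R$ on $W_\C^*$,
$$
\Big|\sum_b\frac{e^{-\pi k^{-1}(b,\bar b)}}{\det k}R(k^{-1}\bar b)\Big|\lesssim\sum_{p_1,\beta}\frac{e^{-\pi k(p_1,\bar p_1)-\pi k_K^{-1}(\beta,\bar\beta)}}{\det k_K}\,\big|R(p_1+k_K^{-1}\bar\beta)\big| .
$$
Here $\beta$ runs over the restrictions $b|_K$. The vector $p_1$ is $k$-orthogonal to $K$, and its class $[p_1]$ runs over a fixed lattice in $(W^*/K)_\C$.
\end{lem}

\begin{proof}
Since $R$ is holomorphic, the summand on the left equals
$$
\int_{W_\C^*}e^{-\pi k(p,\bar p)-2\pi i\Im(p\cdot b)}R(p)\,dp .
$$
The subspace $K$ is rational and is the sum of its $\alpha$-components, so the lattice meets $K^\perp_\C$ in a full lattice. Summing over this sublattice restricts the class of $p$ to its dual. Now integrate over $p_1+K_\C$, using the same identity for $K$.
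\end{proof}

The second lemma is where dimension three enters.

\begin{lem}\label{lem-rank}
Cut $C$ along some of the $\gamma_e$, all with $T_e\geq T$, and let $K'$ be the space of flows vanishing on them. Suppose that a component $v$ has positive genus, at most three boundary circles, and trivial cover. If $p\in W_\C^*$ satisfies $(kp)|_{K'}=0$, then $|D(p)|\lesssim e^{-2\pi T}|p|^r$.
\end{lem}

\begin{proof}
Trivialize the cover over $v$. Then $p$ restricts to a $U_\C$-valued flow $p^v$ on the pants graph of $v$, which has one leg for each boundary circle. Let $K_v\neq0$ be the space of scalar flows on this graph that vanish on the legs. Then $U\otimes K_v\subset K'$.

Set $e^{2\pi iu_e}=0$ in $\Omega_0$ for the cut curves. This changes $\Omega$ and its first derivatives by $O(e^{-2\pi T})$. On the resulting nodal curve, the differential with periods $p$ restricts on $v$ to the differential with at most simple poles and periods $p^v$. Hence, for $\xi\in U$ and $x\in K_v$, the value of the modified period matrix on $(\xi\otimes x,p)$ is
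$$
\Omega^v(x,\ \xi\cdot p^v),
$$
up to a constant real bilinear form. Here $\Omega^v(x,\cdot)$ is the period along $x$ of a scalar differential on $v$. Its derivatives are bounded, and $\Im\Omega^v\gtrsim1$ on $K_v$ by \eqref{eq-period}.

The values of $p^v$ on the legs sum to zero, so they span at most a plane in $U_\C$. Choose a unit vector $\xi\in U_\C$ whose dot product with each of them is zero. Then $x_0=\xi\cdot p^v$ lies in $K_v\otimes\C$. The hypothesis gives $\Omega_2(\xi\otimes x,p)=0$ for all $x\in K_v$. Thus $|(\Im\Omega^v)(x,x_0)|\lesssim e^{-2\pi T}|x||p|$, and so $|x_0|\lesssim e^{-2\pi T}|p|$. It follows that a unit covector $\xi\otimes x$ takes values $O(e^{-2\pi T}|p|)$ on all columns $(\pa\Omega/\pa u_j)p$ of $D(p)$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm-B}}
We use power counting in sectors. The bound \eqref{eq-pbound} below is of the kind used in \cite{Li-modular} to prove ultra-violet finiteness.

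\medskip
\noindent\emph{Step 1}: Terms with $z'\neq0$. Apply Lemma \ref{lem-partial} with $K=0$, so that $p$ runs over a lattice. Fix $e$. If $N_ez'$ or $N_ep$ is nonzero, the Gaussian supplies a factor $e^{-c\ep T_e}$. If both vanish, \eqref{eq-column} supplies it. So each term has density at most a polynomial in $\ep^{-1}$, $|z'|$ and $|p|$ times
$$
\exp\Big(-c\ep^{-1}|z'|^2-c\ep|p|^2-c\ep\sum T_e\Big).
$$
As $|z'|\geq c$, the total contribution is $O(\ep^{-C}e^{-c/\ep})$. From now on $z'=0$ and $R=D\overline D$.

\medskip
\noindent\emph{Step 2}: Sectors. Call $e$ \emph{long} if $t_e\geq1$. Divide the chart into finitely many sectors, according to the set of long edges and the order of the other $t_e$. In a sector, number the other edges $1,\dots,\ell$ so that
$$
t_0:=\ep\le t_1\le\dots\le t_\ell\le t_{\ell+1}:=1 .
$$
For $0\le j\le\ell$, let $\Sigma_j$ be $C$ cut along all $\gamma_e$ with $e\notin\{1,\dots,j\}$. Let $K_j$ be the space of flows vanishing on the cut curves. Apply Lemma \ref{lem-partial} with $K=K_\ell$, and fix a term. Put $p=p_1+k_K^{-1}\bar\beta$, so that $(kp)|_K=\bar\beta$.

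We have $k(p_1,\bar p_1)\gtrsim\sum_{e\text{ long}}t_e|p_e|^2\gtrsim|[p_1]|^2$. Each long edge gives a factor $e^{-ct_e}$. It comes from the Gaussian if $p_e\neq0$, and from the corresponding column of $\overline D$ if $p_e=0$. We keep the factor $D$ for Step 4.

Choose a basis $v_i$ of $K$ adapted to the flag $K_0\subset\dots\subset K_\ell$. Put $t^{(i)}=t_j$, where $j$ is least with $v_i\in K_j$. Then $k_K\asymp\operatorname{diag}(t^{(i)})$. The measure \eqref{eq-measure}, with $\det k_K$ in place of $\det k$, is therefore comparable to
\begin{equation}\label{eq-power}
\prod_{j=0}^\ell\Big(\frac{t_j}{t_{j+1}}\Big)^{\omega_j}\ \prod_{j=1}^\ell\frac{dt_j}{t_j}\prod_{e\text{ long}}dt_e,\qquad\omega_j=r-|\Ed|+j-\dim K_j .
\end{equation}
Our aim is to replace every $\omega_j$ by $1$.

\medskip
\noindent\emph{Step 3}: Scales controlled by the Gaussian. Let $j_0$ be least with $\beta|_{K_{j_0}}\neq0$, and put $j_0=\ell+1$ if $\beta=0$. The restrictions of $\beta$ lie in discrete sets, and $k\lesssim t_j$ on $K_j$. Hence
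$$
1+k_K^{-1}(\beta,\bar\beta)\gtrsim|\beta|^2+t_{j_0}^{-1}.
$$
Next, $|k(v_i,x)|\lesssim t^{(i)}|x|$ for all $x\in W^*$, because $N_e$ kills $K_j$ whenever $\gamma_e$ is cut in $\Sigma_j$. So the matrix $\operatorname{diag}(t^{(i)})^{-1}k_K$ has bounded entries, and its determinant is bounded below. Its inverse is therefore bounded. Apply this to the equation $(kp)|_K=\bar\beta$, writing $p$ as a fixed linear lift of $[p_1]$ plus an element of $K_\C$. We get
\begin{equation}\label{eq-pbound}
|p|\lesssim|[p_1]|+|\beta|/t_{j_0}.
\end{equation}
Thus the Gaussian absorbs any fixed powers of $|p|$ and $t_{j_0}^{-1}$, and remains uniformly summable over $p_1$ and $\beta$. In particular, we may replace $\omega_j$ by $1$ for $j\geq j_0$.

\medskip
\noindent\emph{Step 4}: The remaining scales. Let $j<j_0$. Then $\beta$ is the restriction of a class $z\in\mathfrak z\cap W_\C$ that vanishes on $K_j$. Such a class is Poincar\'e dual to a combination of lifts of the cut curves, so it is zero on the preimage of $\Sigma_j$. By Lemma \ref{lem-top}(1), the cover is trivial over $\Sigma_j$.

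Let the components of $\Sigma_j$ have genera $g_v$ and $n_v$ boundary circles. Then $\dim K_j=\s3g_v$ summed over $v$, while $r-|\Ed|+j=\sum_v(3g_v-3+n_v)$. Therefore
$$
\omega_j=\sum_v(n_v-3).
$$
Call $j$ \emph{bad} if some component has $g_v>0$ and $n_v\le3$. If $j$ is not bad, then $\omega_j\geq1$, unless all components are pairs of pants. That exception occurs only for $j=0$ in a graph chart, and there $\omega_0=0$.

If bad indices exist, let $j$ be the largest. Since $(kp)|_{K_j}=0$, Lemma \ref{lem-rank} gives $|D(p)|\lesssim e^{-2\pi t_{j+1}/\ep}|p|^r$. This absorbs any power of $t_{j+1}/\ep$, hence any powers of $t_{i+1}/t_i$ for $i\le j$. So we may replace these $\omega_i$ by $1$ as well.

\medskip
\noindent\emph{Step 5}: Conclusion. The first product in \eqref{eq-power} now telescopes. In a chart that is not a graph chart, the sum of the terms with $z'=0$ is bounded by a constant times
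$$
\ep\,\prod_{j=1}^\ell\frac{dt_j}{t_j}\prod_{e\text{ long}}e^{-ct_e}dt_e .
$$
Its integral is $O(\ep(1+|\log\ep|)^r)$, which tends to zero.

In a graph chart the same bound holds with $t_1$ in place of the factor $\ep$. It is then independent of $\ep$ and integrable on the whole sector $0<t_1\le\dots\le t_\ell\le1$. The partition of unity may be taken to equal one near the center. Dominated convergence and \eqref{eq-pointwise} show that $w_{\wt\Gamma}$ obeys this bound, and that the contribution of the chart tends to $c_g|\Aut\wt\Gamma|^{-1}\int w_{\wt\Gamma}\,dt$. \qed

\begin{thebibliography}{99}

\bibitem{ACV} D.~Abramovich, A.~Corti, A.~Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra 31 (2003), 3547--3618.

\bibitem{ABBF} O.~Amini, S.~Bloch, J.~I.~Burgos Gil, J.~Fres\'an, \emph{Feynman amplitudes and limits of heights}, Izv. Math. 80 (2016), 813--848.

\bibitem{Behrend} K.~Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. 127 (1997), 601--617.

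\bibitem{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri, C.~Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994), 311--427.

\bibitem{BOPY} J.~Bryan, G.~Oberdieck, R.~Pandharipande, Q.~Yin, \emph{Curve counting on abelian surfaces and threefolds}, Algebr. Geom. 5 (2018), 398--463.

\bibitem{CGL} H.-L.~Chang, S.~Guo, J.~Li, \emph{BCOV's Feynman rule of quintic 3-folds}, arXiv:1810.00394.

\bibitem{CL} K.~Costello, S.~Li, \emph{Quantum BCOV theory on Calabi--Yau manifolds and the higher genus B-model}, arXiv:1201.4501.

\bibitem{Dijkgraaf} R.~Dijkgraaf, \emph{Mirror symmetry and elliptic curves}, in: The moduli space of curves, Progr. Math. 129, Birkh\"auser, 1995, 149--163.

\bibitem{EFM} D.~Eriksson, G.~Freixas i Montplet, C.~Mourougane, \emph{On genus one mirror symmetry in higher dimensions and the BCOV conjectures}, Forum Math. Pi 10 (2022), e19.

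\bibitem{FLZ} B.~Fang, C.-C.~M.~Liu, Z.~Zong, \emph{On the remodeling conjecture for toric Calabi--Yau 3-orbifolds}, J. Amer. Math. Soc. 33 (2020), 135--222.

\bibitem{FLY} H.~Fang, Z.~Lu, K.-I.~Yoshikawa, \emph{Analytic torsion for Calabi--Yau threefolds}, J. Differential Geom. 80 (2008), 175--259.

\bibitem{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{Garcia} L.~Garcia, \emph{Superconnections, theta series, and period domains}, Adv. Math. 329 (2018), 555--589.

\bibitem{GJR} S.~Guo, F.~Janda, Y.~Ruan, \emph{Structure of higher genus Gromov--Witten invariants of quintic 3-folds}, arXiv:1812.11908.

\bibitem{KM} S.~Kudla, J.~Millson, \emph{The theta correspondence and harmonic forms I}, Math. Ann. 274 (1986), 353--378.

\bibitem{Li-elliptic} S.~Li, \emph{BCOV theory on the elliptic curve and higher genus mirror symmetry}, arXiv:1112.4063.

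\bibitem{Li-modular} S.~Li, \emph{Feynman graph integrals and almost modular forms}, Commun. Number Theory Phys. 6 (2012), 129--157.

\bibitem{Li-VA} S.~Li, \emph{Vertex algebras and quantum master equation}, J. Differential Geom. 123 (2023), 461--521.

\bibitem{LW} S.~Li, M.~Wang, \emph{On the exact quantization of BCOV theory on Calabi--Yau manifolds}, arXiv:2610.21927.

\bibitem{MQ} V.~Mathai, D.~Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986), 85--110.

\bibitem{OP} G.~Oberdieck, A.~Pixton, \emph{Gromov--Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations}, Geom. Topol. 23 (2019), 1415--1489.

\bibitem{OS} K.~Oguiso, J.~Sakurai, \emph{Calabi--Yau threefolds of quotient type}, Asian J. Math. 5 (2001), 43--77.

\bibitem{OV} H.~Ooguri, C.~Vafa, \emph{All loop $N=2$ string amplitudes}, Nuclear Phys. B 451 (1995), 121--161.

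\bibitem{Pand} R.~Pandharipande, \emph{Hodge integrals and degenerate contributions}, Comm. Math. Phys. 208 (1999), 489--506.

\bibitem{SYZ} A.~Strominger, S.-T.~Yau, E.~Zaslow, \emph{Mirror symmetry is T-duality}, Nuclear Phys. B 479 (1996), 243--259.

\bibitem{Tourkine} P.~Tourkine, \emph{Tropical amplitudes}, Ann. Henri Poincar\'e 18 (2017), 2199--2249.

\bibitem{WY} M.~Wang, J.~Yan, \emph{Feynman graph integrals on K\"ahler manifolds}, arXiv:2507.09170.

\bibitem{Zinger} A.~Zinger, \emph{The reduced genus 1 Gromov--Witten invariants of Calabi--Yau hypersurfaces}, J. Amer. Math. Soc. 22 (2009), 691--737.

\end{thebibliography}
\end{document}
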